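\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathscr H}
\newcommand{\Ah}{\mathbb A}
\newcommand{\Da}{\Delta_\alpha}
\newcommand{\h}{h_{\rm ex}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Critical current of a pinned Ginzburg-Landau energy]{Magnetic Ginzburg-Landau energy with a periodic pinning term: the critical current and Bean's critical state}
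\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider the $2D$ magnetic Ginzburg-Landau energy with a smooth pinning term of fixed contrast and of period $\delta\to0$. We study its metastable states, that is, the configurations which minimize the energy in every disc whose radius is a small fraction of the period. We prove that, where vortices are present, their macroscopic current is confined to an explicit convex set of size $|\ln\e|/\delta$. This set is given by the gradient of the pinning potential in harmonic coordinates. Conversely, we construct local minimizers with a prescribed macroscopic field, including states which trap flux without applied field. Under a geometric condition on the wells, and for $|\ln\e|/\delta\ll\h\ll|\ln\e|/\delta^2$, the two results match: the closure of the set of limiting fields is exactly the set of equilibria of Bean's model. We also prove that this hysteresis disappears at fields of order $|\ln\e|/\delta^2$.
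\end{abstract}
\maketitle

\section{Introduction}

In a strong magnetic field a type II superconductor is threaded by vortices. A current pushes them, and their motion dissipates energy. Impurities are added to hold the vortices in place, and their efficiency is measured by the \emph{critical current}: the largest current that the pinned vortices withstand.

The standard description of such materials is the critical state model of Bean \cite{Bean} [see \cite{Pr} for its variational form]. It postulates that the equilibria of a cylindrical sample are all the fields $h$ which equal the applied field on the boundary and satisfy $|\n h|\leq j_c$, for a material constant $j_c$. This large set of equilibria accounts for hysteresis and for flux trapping. The passage from Ginzburg-Landau theory to this model has been made by formal arguments \cite{CR,Ch}. Duerinckx and Serfaty \cite{DuS} obtained mean-field equations for pinned vortices and put forward the effective law for rapidly oscillating pinning as a largely open question. To our knowledge, Bean's constraint has not been rigorously derived from the Ginzburg-Landau energy. The purpose of this article is to derive it and to compute the critical current.

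The known results on rapidly oscillating pinning mostly concern global minimizers. Aftalion, Sandier and Serfaty \cite{ASS} found a homogenized free boundary problem [see \cite{BR} for holes and \cite{DRS} for oscillations below the coherence length]. Our starting point is the work of Dos Santos \cite{DS}, who obtained sharp critical fields for diluted periodic inclusions and proved that the finitely many vortices lie in the inclusions. Global minimizers, however, do not detect the critical current. Without pinning, local minimizers with many vortices were constructed in \cite{CS,CJ}, and limits of critical points and of stable ones are studied in \cite[Chapter 13]{SS} and \cite{Ro}. In that case, when the limit is regular, the current vanishes on the support of the vorticity. For pinning in dimension three, see \cite{DVR} on the first critical field and \cite{Rom} on the metastability of the vortexless state.

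We work with the energy of \cite{DS},
\[
\E(u,A)=\frac12\int_\Om|\n u-iAu|^2+\frac1{2\e^2}(a_\e^2-|u|^2)^2+|\curl A-\h|^2,
\]
where
\begin{itemize}
\item $\Om\subset\R^2$ is open, bounded, smooth and simply connected,
\item $(u,A)\in\HH:=H^1(\Om,\C)\times H^1(\Om,\R^2)$,
\item $a_\e^2(x)=\alpha_\delta(x):=\alpha(x/\delta)$, where $\alpha\in C^\infty(\R^2,[b^2,1])$ is $\Z^2$-periodic and $b\in(0,1)$. Both $\alpha$ and $b$ are independent of $\e$.
\end{itemize}
We write $L:=|\ln\e|$. Throughout, $\e$ tends to $0$ along a sequence and
\begin{equation}\label{Hyp}
\delta\to0,\qquad|\ln\delta|=o(L),\qquad0\leq\h=O(L/\delta^2).
\end{equation}
For instance $\delta$ may be any negative power of $L$.

\begin{defi}
Let $\eta\in(0,1]$. We say that $(u,A)\in\HH$ is \emph{$\eta$-metastable} if $\E(u,A)\leq\E(u',A')$ whenever $(u',A')\in\HH$ agrees with $(u,A)$ outside a disc of radius $\eta\delta$ [the disc may cross $\p\Om$]. Put
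\[
H_\e:=\frac\delta L(\curl A-\h).
\]
A \emph{profile} is a weak $H^1$ limit of $H_\e$ along a subsequence of $\eta$-metastable states, with $\eta$ independent of $\e$. A function $H$ is \emph{realized} if, for some $\eta>0$ and all small $\e$, there are $\eta$-metastable states which are also local minimizers of $\E$ in $\HH$ and for which $H_\e\rightharpoonup H$ in $H^1$.
\end{defi}

We assume no bound on the energy, and nothing on the number or the signs of the vortices. We shall see that $H_\e$ is automatically bounded in $H^1_0(\Om)$ and that profiles are Lipschitz.

Let $\Da:=\Div(\alpha^{-1}\n\,\cdot\,)$. The \emph{harmonic coordinates} $\chi=(\chi_1,\chi_2)$ are defined by $\Da\chi_i=0$, with $\chi-{\rm id}$ periodic and $\chi(0)=0$. They form a diffeomorphism of $\R^2$ [see Section \ref{SecFacts}]. We set
\[
V:=\tfrac12\,\alpha\circ\chi^{-1},\qquad K:={\rm conv}\{\pm\n V(y)\,|\,y\in\R^2\},\qquad k(e):=\max_{p\in K}p\cdot e .
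\]
Let $\T$ be the set of $p\in\R^2$ for which there is a bounded open set $T$ [a \emph{trap}] such that
\[
\min_{\overline T}\left(p\cdot\chi+\tfrac12\alpha\right)<\min_{\p T}\left(p\cdot\chi+\tfrac12\alpha\right).
\]
The set $\T$ is open and contained in $K$. It contains $-\n V(y)$ whenever $D^2V(y)>0$.

These sets have a simple meaning. Where $\n H=p$, a lone vortex feels the potential $2\pi L(p\cdot\chi+\alpha/2)$, and it can be trapped if $p\in\T$. This picture ignores the interactions. Metastability allows a cell to contain of the order of $L$ vortices of either sign, and these create currents as large as the critical one.

Our results are sharp under the following condition on the wells:
\begin{equation}\label{W}
\emptyset\neq{\rm int}\,K\subset\T.
\end{equation}
It holds for diluted round inclusions with a nondegenerate smooth profile. In that case $K$ is asymptotically a disc whose radius is given by an ODE [Proposition \ref{PropRound}].

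\begin{thm}\label{ThmA}
Assume \eqref{Hyp} and $L/\delta\ll\h\ll L/\delta^2$.
\begin{enumerate}
\item Every profile belongs to
\[
\mathcal B_K:=\{H\in W^{1,\infty}(\Om)\,|\,H=0\text{ on }\p\Om,\ \n H\in K\text{ a.e.}\}.
\]
\item Every $H\in C^\infty(\overline\Om)$ with $H=0$ on $\p\Om$ and $\n H\in\T$ in $\overline\Om$ is realized.
\item If \eqref{W} holds, then the set of profiles and the set of realized functions both have closure $\mathcal B_K$ in $C^0(\overline\Om)$.
\end{enumerate}
\end{thm}

The supercurrent is $-\n^\bot\curl A$, so Theorem \ref{ThmA} is Bean's law, with the disc of radius $j_c$ replaced by $(L/\delta)K$. It also gives Bean's formula for the width of the hysteresis loop. Under \eqref{W}, the largest element of $\mathcal B_K$ is the critical state $H_K(x)=\min_{z\in\p\Om}k(x-z)$. Hence the limits of the magnetization $\frac\delta L\int_\Om(\curl A-\h)$ form a dense subset of $[-\int_\Om H_K,\int_\Om H_K]$. In contrast, the profile of the global minimizers is $0$.

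At lower fields a part of the sample may be free of vortices. Let $\Ah:=\int_{[0,1]^2}\alpha^{-1}D\chi$ be the homogenized matrix of $\Da$.

\begin{thm}\label{ThmB}
Assume \eqref{Hyp} and $\delta\h/L\to h_0\in[0,\infty)$. For a function $H$ write $\mu:=-\Div(\Ah\n H)+H+h_0$.
\begin{enumerate}
\item Let $H$ be a profile. After extraction, let $S\subset\overline\Om$ be the Hausdorff limit [possibly empty] of the zero sets of the corresponding $u_\e$. Then $\mu=0$ in $\Om\setminus S$, and for every $x_0\in S\cap\Om$
\[
\lim_{s\to0}\ \|\dist(\n H,K)\|_{L^\infty(B(x_0,s))}=0.
\]
\item Let $H\in C^\infty(\overline\Om)$ vanish on $\p\Om$. If $\n H\in\T$ on $\supp\mu^+$ and $-\n H\in\T$ on $\supp\mu^-$, then $H$ is realized.
\end{enumerate}
\end{thm}

For example, suppose $0\in\T$, and take $\h=0$ and a small smooth $\mu\geq0$, $\mu\not\equiv0$. We obtain local minimizers which keep a flux of order $L/\delta$ in a simply connected sample without applied field.

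The third theorem shows that the upper limit on $\h$ in Theorem \ref{ThmA} has the right order.

\begin{thm}\label{ThmC}
Assume \eqref{Hyp} and $\delta^2\h/L\to\beta_\infty\in(0,\infty)$.
\begin{enumerate}
\item If $\beta_\infty>\frac12\max(-\Delta\ln\alpha)$, then the only profile is $0$.
\item For each $H$ as in Theorem \ref{ThmA}(2) there is $\beta_H>0$ such that $H$ is realized if $\beta_\infty<\beta_H$.
\end{enumerate}
\end{thm}

\begin{remark}
These results are static: we do not derive the evolution law of Bean's model. We need $\alpha$ smooth, so the step function of \cite{DS} is not covered. Without \eqref{W} we only locate the critical current between $\T$ and $K$. An analogous description of local minimizers by a range of admissible slopes is known for the Alt-Caffarelli functional \cite{Fe}.
\end{remark}

\section{Notation}

\begin{itemize}
\item We identify $\R^2$ with $\C$. We write $x^\bot=(-x_2,x_1)$, $x\wedge y=x_1y_2-x_2y_1$, $\n^\bot=(-\p_2,\p_1)$ and $t^\pm=\max(\pm t,0)$.
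\item For $(v,A)\in\HH$ we let $h=\curl A$, $\n_Av=\n v-iAv$, $j=v\wedge\n_Av$ and
\[
m(x,r):=\int_{B(x,r)\cap\Om}|\n_Av|^2+\e^{-2}(1-|v|^2)^2 .
\]
\item $\omega_\rho\geq0$ is a standard radial mollifier supported in $B(0,\rho)$.
\item $\beta_\e:=\delta^2\h/L$. By \eqref{Hyp} it is bounded.
\item All statements are for small $\e$. The constants $C$ and the terms $o(1)$ are uniform over the configurations considered. A subscript, as in $C_\gamma$, shows an additional dependence.
\item $X\prec Y$ means $X\leq(L/\delta)^CY$. By \eqref{Hyp}, $X\prec\e^s$ with a fixed $s>0$ implies $X=o(1)$.
\end{itemize}

\section{Classical facts and the general existence theorem}\label{SecFacts}

\noindent{\bf Coulomb gauge.} Up to a gauge transformation, $\Div A=0$ in $\Om$ and $A\cdot\nu=0$ on $\p\Om$. Then $A$ depends linearly on $h$, and elliptic regularity gives $\|A\|_{W^{1,4}}\leq C\|h\|_{L^4}$ and $\|A\|_{H^2}\leq C\|h\|_{H^1}$ [see \cite[Chapter 3]{SS}].

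\medskip\noindent{\bf Lassoued-Mironescu decoupling.} Let $U:\Om\to[b,1]$ be the positive minimizer of the energy without magnetic field. By \cite{LM} [see \cite[Section 3]{DS}], $\E(Uv,A)$ differs by a constant from
\[
\F(v,A):=\frac12\int_\Om U^2|\n_Av|^2+\frac{U^4}{2\e^2}(1-|v|^2)^2+|h-\h|^2 .
\]
We have
\begin{equation}\label{EstU}
|\n U|\leq C/\e,\qquad|U^2-\alpha_\delta|\leq C\e/\delta.
\end{equation}
The first bound is a standard elliptic estimate. For the second, $w=U-a_\e$ solves $-\Delta w+\e^{-2}U(U+a_\e)w=\Delta a_\e$ with $\p_\nu w=-\p_\nu a_\e$, and $U(U+a_\e)\geq2b^2$. Compare $w$ with $\pm C(\e/\delta)(1+\exp(-b\mathfrak d/\e))$, where $\mathfrak d\geq0$ is smooth, $|\n\mathfrak d|\leq1$, and $\mathfrak d=\dist(\cdot,\p\Om)$ near $\p\Om$.

\medskip\noindent{\bf Harmonic coordinates.} Alessandrini and Nesi proved that, in dimension two, $\chi$ is a homeomorphism of $\R^2$ \cite{AN1}, and that its Jacobian does not vanish when the coefficient is H\"older continuous \cite[Theorem 1.1]{AN2}. By periodicity $\chi$ is a smooth bi-Lipschitz diffeomorphism. Since $\Da\chi_i=0$,
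\begin{equation}\label{NonDiv}
\Da(\Phi\circ\chi)=(\mathfrak a:D^2\Phi)\circ\chi,\qquad\mathfrak a\circ\chi:=\alpha^{-1}D\chi\,D\chi^T,
\end{equation}
and $\mathfrak a$ is uniformly elliptic.

\medskip\noindent{\bf Elliptic estimates.} Let $w\geq0$, let $N\geq0$ be a constant, and consider concentric discs. The weak Harnack inequality and the local maximum principle \cite[Theorems 8.18 and 8.17]{GT} read, with $C=C(b)$,
\begin{align}
\Da w\leq N\text{ in }B_{2r}&\ \Longrightarrow\ r^{-1}\|w\|_{L^2(B_r)}\leq C\big(\inf_{B_{r/2}}w+Nr^2\big),\label{WH}\\
\Da w\geq-N\text{ in }B_r&\ \Longrightarrow\ \sup_{B_{r/2}}w\leq C\big(r^{-1}\|w\|_{L^2(B_r)}+Nr^2\big).\label{LMP}
\end{align}
We also use the periodic homogenization theorem \cite{BLP}: if $w_\delta\rightharpoonup w$ in $H^1_{\rm loc}$ and $\Div(\alpha_\delta^{-1}\n w_\delta)$ converges in $L^2_{\rm loc}$, then its limit is $\Div(\Ah\n w)$.

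\medskip
The existence statements of the introduction are contained in the next theorem.

\begin{thm}\label{ThmD}
Assume \eqref{Hyp} and $\delta\h/L\to h_0\in[0,\infty]$. Let $H\in C^\infty(\overline\Om)$ vanish on $\p\Om$. If $h_0<\infty$ let $\Sigma^\pm:=\supp\mu^\pm$, with $\mu$ as in Theorem \ref{ThmB}. If $h_0=\infty$ let $\Sigma^+:=\overline\Om$ and $\Sigma^-:=\emptyset$. Suppose that $\pm\n H\in\T$ on $\Sigma^\pm$. Then there is $\beta_H>0$, depending only on $\Om$, $\alpha$, $H$ and $h_0$, such that $H$ is realized if $\limsup\beta_\e<\beta_H$.
\end{thm}

\section{Plan of the article and proof of Theorems \ref{ThmA}, \ref{ThmB} and \ref{ThmC}}

In Section \ref{SecTool} we reduce a metastable state to a system of point vortices. The energy may be of order $L^2/\delta^2$, but we compute the cost of moving one vortex up to $o(L)$. The outcome is Proposition \ref{PropRed}.

In Section \ref{SecUpper} we bound the current. Near each vortex the field solves an approximate obstacle problem, which forces its gradient in harmonic coordinates to be close to $K$. Away from the vortices the field solves a two-dimensional equation in nondivergence form. Its gradient is therefore a quasiregular map, up to a lower order term, and this carries the constraint to large scales with no loss in the constant. The first assertions of Theorems \ref{ThmB}, \ref{ThmA} and \ref{ThmC} are proved in Sections \ref{SecB}, \ref{SecA} and \ref{SecC}.

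In Section \ref{SecConstr} we prove Theorem \ref{ThmD}, and hence the second assertions of the three theorems. We add to $\F$ a chemical potential for the vortices, which is constant in each trap. A global minimizer of this tilted energy has all its vortices in the traps. The added term is then a topological invariant, so this configuration is a local minimizer of $\F$.

Theorem \ref{ThmA}(3) follows from (1) and (2). Indeed $\mathcal B_K$ is closed. Under \eqref{W} we have $0\in{\rm int}\,K$, since $K$ is convex and symmetric. For $H\in\mathcal B_K$, $0<t<1$ and $s>0$, the function $t\,{\rm sign}(H)(|H|-s)^+$ has compact support in $\Om$ and gradient in $tK\subset\T$. The same is true of its mollifications at small scales. These are realized, and they approximate $H$ uniformly.

\section{Tool box}\label{SecTool}

\subsection{The tilted energy}

Fix a smooth function $f$ on $[0,\infty)$, constant near $0$, with $0\leq f(s)\leq s^{-2}$ and with $f(s)=s^{-2}$ for $s\geq1/2$. Writing $f$ for $f(|v|)$, we set
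\[
\Theta(v,A):=fj+A=f\,v\wedge\n v+(1-f|v|^2)A,\qquad J:=\curl\Theta .
\]
Where $|v|>1/2$, $\Theta$ is the gradient of the phase of $v$ and $J=0$. For a Lipschitz function $c$ on $\R^2$ which vanishes outside $\Om$, let
\[
\G_c(v,A):=\F(v,A)+L\int_\Om\n^\bot c\cdot\Theta=\F(v,A)-L\int_\Om cJ .
\]
Since $\n^\bot c$ is orthogonal to gradients, $\G_c$ is gauge invariant. The added term equals $L\int f\,\n^\bot c\cdot j-L\int ch$. It is weakly continuous, and $|fj|\leq C|\n_Av|$. The direct method in the Coulomb gauge thus gives a minimizer of $\G_c$ in $\HH$.

In all of Section \ref{SecTool}, $\eta$ and $\Lambda$ are fixed and we are in one of two cases:
\begin{itemize}
\item[(M)] $c=0$ and $(Uv,A)$ is $\eta$-metastable;
\item[(G)] $|\n c|\leq\Lambda/\delta$ and $(v,A)$ minimizes $\G_c$ in $\HH$ [we then take $\eta=1$].
\end{itemize}
In both cases $(v,A)$ minimizes $\G_c$ in discs of radius $\eta\delta$, and it is a critical point by a partition of unity. Also $|v|\leq1$. This is the usual maximum principle in case (M), and it follows by truncation in case (G), since truncation does not change $\Theta$.

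The equation for $A$ says that $h-\h\in H^1_0(\Om)$ and
\begin{equation}\label{EqA}
-\n^\bot h=U^2j-L(1-f|v|^2)\n^\bot c .
\end{equation}
We extend $h-\h$ by $0$. Since $0\leq1-f|v|^2\leq C(1-|v|^2)$ and $\e L/\delta\leq1$,
\begin{equation}\label{Gradh}
\int_{B(x,r)}|\n h|^2\leq Cm(x,r).
\end{equation}
The first variation of $f\,v\wedge\n v$ in a direction $\xi$ is a gradient plus $O(|\n v||\xi|)$. So the tilt adds to the equation for $v$ a term bounded by $C(L/\delta)(|\n v|+|A|)$, and no boundary term. In the Coulomb gauge, which we use unless otherwise stated, $v$ and $A$ are therefore in $H^2$ and $\p_\nu v=0$ on $\p\Om$.

\subsection{A universal energy bound}

The proof of the next lemma uses the averaged projections of Hardt, Kinderlehrer and Lin \cite{HKL} [see \cite{Ri} for their use with a logarithmic loss].

\begin{lem}\label{LemEnergy}
For $x\in\overline\Om$ and $\gamma\in(0,1)$ we have $m(x,\delta)\leq CL^2$ and $m(x,\e^\gamma)\leq C_\gamma L$.
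\end{lem}

\begin{proof}
Let $M:=\sup_xm(x,\delta)$. By \eqref{Gradh}, $\|h-\h\|_{L^4}\leq C\sqrt M/\delta$. Hence $|A(z)-A(x)|\leq C\h r+C\sqrt{rM}/\delta$ for $|z-x|\leq r$. Fix $x\in\overline\Om$ and $r\leq\eta\delta$. After a linear gauge transformation, $A(x)=0$ and
\[
\int_{B(x,r)\cap\Om}|A|^2\leq CN,\qquad N:=(r/\delta)^2(L^2+\delta M).
\]

\noindent{\bf Step 1. We prove that}
\begin{equation}\label{HKL}
m(x,r/2)\leq CL\sqrt X+CN,\qquad X:=1+N+m(x,r)-m(x,r/2).
\end{equation}
For $|y|<1/4$ let $R_y$ be the retraction of $\overline B(0,1)\setminus\{y\}$ onto the unit circle along the rays issued from $y$. Put $\Pi_y(z):=\min(1,|z-y|/\e)R_y(z)$. Then $|D\Pi_y(z)|\leq C/\max(|z-y|,\e)$ and $|\Pi_y(z)-z|\leq C(1-|z|)$. For each $z$, the mean over $y$ of $|D\Pi_y(z)|^2+\e^{-2}(1-|\Pi_y(z)|^2)^2$ is at most $CL$.

Cut $B(x,r)\setminus B(x,r/2)$ into $\lceil\sqrt X\rceil$ annuli of equal width $t$. On one of them, say $\{s<|\cdot-x|<s+t\}$, the integral of $|\n v|^2+\e^{-2}(1-|v|^2)^2$ is at most $C\sqrt X$. Let $\zeta_1$ and $\zeta_2$ be radial cutoffs which increase from $0$ to $1$ across its inner half and its outer half respectively, with $\int|\n\zeta_i|^2\leq C\sqrt X$. Define
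\[
v':=(1-\zeta_2)\Pi_y(\zeta_1v)+\zeta_2v .
\]
Then $v'=v$ outside $D:=B(x,s+t)\cap\Om$, and $0\leq1-|v'|\leq C(1-|v|)$ where $\zeta_2>0$. By averaging we find $y$ such that
\[
\int_D|\n_Av'|^2+\e^{-2}(1-|v'|^2)^2\leq CL\sqrt X+CN .
\]
For $w\in\{v,v'\}$, the part of the tilt in $D$ which depends on $w$ is at most $C(Lr/\delta)\|\n_Aw\|_{L^2(D)}\leq C\sqrt N\|\n_Aw\|_{L^2(D)}$. Minimality and Young's inequality give \eqref{HKL}.

\medskip\noindent{\bf Step 2. Iteration.} With $r=\eta\delta$ and a covering, \eqref{HKL} gives $M\leq CL\sqrt{L^2+M}+C(L^2+\delta M)$. Thus $M\leq CL^2$.

Now let $m_n:=m(x,2^{-n}\delta/L)$. For these radii $N\leq C$, so $m_{n+1}\leq C_0L(1+m_n-m_{n+1})^{1/2}$. As long as $m_{n+1}\geq2C_0L$ we get $m_n\geq m_{n+1}+m_{n+1}^2/(CL^2)$. Since $m_{n+1}\leq CL^2$, this yields $1/m_{n+1}-1/m_n\geq1/(CL^2)$. Therefore $m_n\leq CL+CL^2/n$. By \eqref{Hyp}, $n=\lfloor\gamma L\rfloor$ satisfies $2^{-n}\delta/L\geq\e^\gamma$, and the lemma follows.
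\end{proof}

By Lemma \ref{LemEnergy} and \eqref{Gradh}, $H_\e$ is bounded in $H^1_0(\Om)$. Moreover $\F(v,A)\prec1$ and $\|A\|_{L^\infty}\prec1$. With \eqref{EstU}, the equation for $v$ gives
\begin{equation}\label{Eqv}
|\Delta v|\leq C(\e^{-2}+\e^{-1}|\n v|)\text{ in }\Om,\qquad\p_\nu v=0\text{ on }\p\Om .
\end{equation}

\subsection{Construction of the bad discs}

Fix $0<s<s'<1$ and $x\in\overline\Om$. For $\e\leq r\leq\e^s$ let $D_r:=B(x,r)\cap\Om$ and
\[
E(w,D_r):=\frac12\int_{D_r}|\n w|^2+\frac{\alpha_\delta(x)}{2\e^2}(1-|w|^2)^2 .
\]
If $|w|\leq1$ and $E(w,D_r)\prec1$, the contribution of $D_r$ to $\G_c(w,A)$ is $\alpha_\delta(x)E(w,D_r)+o(1)$, up to a term independent of $w$. Indeed the errors are $\prec r$. So $v$ minimizes $E(\cdot,D_r)$ up to $o(1)$, for its own values on $\p B(x,r)\cap\Om$.

We only consider the cases $\overline B(x,r)\subset\Om$ and $x\in\p\Om$. Call $r\in[\e^{s'},\e^s]$ \emph{good} if $r$ times the integral of the density of $E$ over $\p B(x,r)\cap\Om$ is at most $C_{s,s'}$. By Lemma \ref{LemEnergy} and Fubini's theorem, good radii exist for a suitable constant.

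On a good circle $|v|\to1$ uniformly, and $v=|v|\exp(i(d\theta+\phi))$ with $d$ and $\|\phi'\|_{L^2(0,2\pi)}$ bounded. [If $x\in\p\Om$, we first extend $v$ from the arc to the circle by reflection, and then $d=0$.] Interpolate $|v|$ to $1$, and $\phi$ to its mean, across an annulus of width $r/2$ inside or outside the circle. This costs $O(1)$. The minimal energy in a disc of radius comparable to $r$ with boundary datum $\exp(id\theta)$ is $\pi|d|\ln(r/\e)+O(1)$ \cite{BBH}. Hence, for a good radius,
\begin{equation}\label{Good}
\big|E(v,D_r)-\pi|d|\ln(r/\e)\big|\leq C_{s,s'} .
\end{equation}
If the scaled energy on the circle is $o(1)$, the same construction gives $d=0$ and $E(v,D_r)=o(1)$.

\begin{lem}\label{LemDiscs}
Let $0<\gamma\leq1/20$, $\rho:=\e^\gamma$ and $Z:=\{|v|\leq3/4\}$. There are finitely many points $z_i$ [possibly none], at distance at least $\sqrt\rho$ from each other and from $\p\Om$, such that $Z\subset\bigcup_i\overline B(z_i,2\e^{1/4})$ and $d_i:=\deg_{\p B(z_i,\rho)}(v)=\pm1$. Moreover $m(z_i,\rho)\leq CL$, with $C$ independent of $\gamma$.
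\end{lem}

\begin{proof}
{\bf Step 1. If $r\geq\e^{1/2}$ is good and $d=0$, then $Z\cap B(x,r/4)=\emptyset$.}

By \eqref{Good}, $E(v,D_r)$ is bounded. Let $z\in B(x,r/4)\cap\overline\Om$. If $\dist(z,\p\Om)>\e^{3/4}$, choose a circle centered at $z$, with radius in $[\e^{7/8},\e^{3/4}]$ and scaled energy $O(1/L)$. Otherwise choose such an arc centered at the nearest boundary point, with radius in $[2\e^{3/4},\e^{5/8}]$. In both cases the energy in $B(z,\e)\cap\Om$ is $o(1)$. By \eqref{Eqv} and the local $H^2$ estimate, $v(z+\e\,\cdot)$ is bounded in $C^{1/2}$ near $0$. Hence $|v(z)|=1-o(1)$.

\medskip\noindent{\bf Step 2. Isolation.} Let $s:=\gamma/4$. Step 1 at boundary points gives $\dist(Z,\p\Om)>2\e^s$. At $x\in Z$ it shows that every good circle with radius in $[\e^{1/2},\e^s]$ has nonzero degree. Using \eqref{Good} with $r\in[\e^{1/3},\e^{1/4}]$ we get
\begin{equation}\label{TwoThirds}
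E(v,B(x,\e^{1/4}))\geq\tfrac23\pi L-C\qquad\text{for all }x\in Z .
\end{equation}
Fix $x\in Z$. By \eqref{TwoThirds} and Lemma \ref{LemEnergy}, $Z\cap\overline B(x,\e^s)$ is covered by at most $C_\gamma$ closed discs of radius $2\e^{1/4}$. By the pigeonhole principle there is $\sigma=\sigma(\gamma)>0$ such that one of the annuli
\[
\{\e^{t+3\sigma}\leq|\cdot-x|\leq\e^t\},\qquad t\in(s+3\sigma\Z)\cap[s,2s-3\sigma],
\]
does not meet $Z$. Choose good radii $r_1\in[\e^{t+3\sigma},\e^{t+2\sigma}]$ and $r_2\in[\e^{t+\sigma},\e^t]$. They carry the same degree $d\neq0$.

\medskip\noindent{\bf Step 3. Conclusion.} By \eqref{Good} at $r_1$ and at $r_2$,
\[
\pi|d|\ln\frac{r_1}\e+\frac9{16}\pi d^2\ln\frac{r_2}{r_1}\leq\pi|d|\ln\frac{r_2}\e+C_\gamma .
\]
Since $r_2/r_1\to\infty$, this forces $|d|=1$. Then $E(v,B(x,r_2))\leq\pi L+C_\gamma$, and $B(x,r_2)$ cannot contain two disjoint discs as in \eqref{TwoThirds}. So $Z\cap B(x,r_2)\subset\overline B(x,2\e^{1/4})$. As $r_2>\sqrt\rho$, it suffices to take for $\{z_i\}$ a maximal $\sqrt\rho$-separated subset of $Z$.
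\end{proof}

\subsection{Inserting and removing a vortex}

We keep $\gamma$ and $\rho$, and we let
\[
\Om':=\{x\in\Om\,|\,\dist(x,\p\Om)>10\rho\},\qquad\varphi:=L^{-1}\omega_\rho*(h-\h).
\]
By Lemma \ref{LemEnergy} and \eqref{Gradh}, $|\n\varphi|\leq C_\gamma L^{-1/2}/\rho$. Thus
\begin{equation}\label{Osc}
\varphi,\ c\text{ and }\alpha_\delta\text{ vary by }o(1)\text{ over distances }O(\rho).
\end{equation}
An \emph{operation} is a triple $(y,\sigma,\tau)$ of one of two kinds:
\begin{itemize}
\item an insertion: $y\in\overline{\Om'}$, $\sigma=\pm1$ and $\tau=1$;
\item a removal: $y=z_i$, $\sigma=-d_i$ and $\tau=-1$.
\end{itemize}
Its \emph{cost} is $\tau\alpha_\delta(y)/2+\sigma(\varphi-c)(y)$.

\begin{lem}\label{LemMove}
The following hold with $C$ independent of $\gamma$.
\begin{enumerate}
\item Two operations with $\sigma_1=-\sigma_2$ and $|y_1-y_2|\leq\eta\delta/4$ have total cost at least $-C\sqrt\gamma$.
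\item In case {\rm(G)}, every operation has cost at least $-C\sqrt\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
If $|y_1-y_2|\leq10\rho$, at most one of the operations is a removal and (1) follows from \eqref{Osc}. We exclude this case and prove both assertions together. The index $l$ runs over the operations.

\medskip\noindent{\bf Step 1. The competitor.} Let $x_l=y_l$ for a removal, and let $x_l$ be any point of $B(y_l,\rho)$ for an insertion. There is a map $w$ of modulus one, smooth away from the $x_l$, such that
\begin{itemize}
\item $|\n w|\leq C\sum_l|x-x_l|^{-1}$,
\item $w$ is a constant multiple of $((x-x_l)/|x-x_l|)^{\sigma_l}$ in $B(x_l,\rho)$,
\item in case (1), $w=1$ outside $B(y_1,\eta\delta)$.
\end{itemize}
To obtain it, take the product of these elementary maps. In case (1), cut off the regular part of its phase in each $B(x_l,2\rho)$, and cut off its single-valued phase in $B(y_1,\eta\delta)\setminus B(y_1,\eta\delta/2)$.

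For each insertion, multiply $w$ by $\min(1,|x-x_l|/\e)$, keeping the name $w$. For each removal, choose a good radius $r_l\in[\rho^2,\rho]$ and let $D_l:=B(x_l,r_l)$. Put $v':=vw$ outside the $D_l$. On $\p D_l$ the map $vw$ has degree $0$ and bounded scaled energy. We extend it to $D_l$ with $|v'|\leq1$ and $E(v',D_l)\leq C_\gamma$.

Let $X:=w\wedge\n w$ outside the $D_l$ and $X:=0$ inside. Then $\curl X=2\pi\sum_l\sigma_l\nu_l$. Here $\nu_l$ is the uniform probability on $B(x_l,\e)$ for an insertion, and on $\p D_l$ for a removal.

\medskip\noindent{\bf Step 2. Its energy.} We have
\[
|\n_A(vw)|^2=|w|^2|\n_Av|^2+|v|^2|\n w|^2+2j\cdot(w\wedge\n w)+\tfrac12\n|v|^2\cdot\n|w|^2 .
\]
The last term and the change in the potential are supported in the discs $B(x_l,\e)$. They contribute at most $C\sqrt L$, by Lemma \ref{LemEnergy}. The second term contributes at most $C\gamma L$ outside the discs $B(x_l,\rho^2)$, and at most $\pi\alpha_\delta(y_l)L+o(L)$ in such a disc for an insertion. By \eqref{Good}, a removal saves at least $\pi\alpha_\delta(y_l)(1-2\gamma)L-C_\gamma$ in $D_l$. Finally $\Theta(v',A)-\Theta(v,A)=f|v|^2X$ outside the discs $D_l$ and $B(x_l,\e)$, and these discs contribute $o(1)$ to the tilt. Minimality therefore gives
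\[
0\leq\pi L\sum_l\tau_l\alpha_\delta(y_l)+\int_\Om\big(U^2j+Lf|v|^2\n^\bot c\big)\cdot X+C\gamma L .
\]
By \eqref{EqA} the integral equals
\[
-\int_\Om\n^\bot(h-Lc)\cdot X=2\pi\sum_l\sigma_l\int(h-\h-Lc)\,d\nu_l .
\]

\noindent{\bf Step 3. Averaging.} For an insertion, average over $x_l$ with the weight $\omega_\rho(x_l-y_l)$. By \eqref{Osc}, the last integral becomes $L(\varphi-c)(y_l)+o(L)$.

For a removal, the means of $h$ on $\p B(y_l,t)$ and on $\p B(y_l,\rho)$ differ by at most $\|\n h\|_{L^2(B(y_l,\rho))}\sqrt{\ln(\rho/t)}$ for $t<\rho$. This norm is at most $C\sqrt L$ by Lemma \ref{LemDiscs}. Since $\omega_\rho$ is radial and $r_l\geq\rho^2$, the last integral is $L(\varphi-c)(y_l)+O(\sqrt\gamma L)$. It remains to divide by $2\pi L$.
\end{proof}

\subsection{Reduction to point vortices}

\begin{prop}\label{PropRed}
There are $\rho=\rho(\e)$ and $\vartheta=\vartheta(\e)\to0$, with $\rho/\delta\leq\vartheta$, such that the following holds in cases {\rm(M)} and {\rm(G)}. The set $\{|v|\leq3/4\}$ is covered by disjoint discs $B_i=\overline B(z_i,\rho)\subset\Om'$ of degrees $d_i=\pm1$. Let $\psi\in H^1_0(\Om')$, extended by $0$, solve
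\begin{equation}\label{London}
-\Div(\alpha_\delta^{-1}\n\psi)+\psi+\frac\h L=\frac{2\pi}L\sum_id_i\,\omega_\rho(\cdot-z_i)\quad\text{in }\Om' .
\end{equation}
Then $\|\delta\psi-H_\e\|_{L^2(\Om)}\leq\vartheta$. In case {\rm(M)}, for $y,y'\in\overline{\Om'}$ and $x\in B_i$,
\begin{align}
|\psi(y)-\psi(y')|&\leq2&&\text{if }|y-y'|\leq\eta\delta/4,\label{M1}\\
d_i\psi(x)+\tfrac12\alpha_\delta(x)&\leq d_i\psi(y)+\tfrac12\alpha_\delta(y)+\vartheta&&\text{if }|y-z_i|\leq\eta\delta/4,\label{M2}\\
d_l(\psi(x)-\psi(z_l))&\geq b^2-\vartheta&&\text{if }d_l=-d_i,\ |z_l-z_i|\leq\eta\delta/4.\label{M3}
\end{align}
In case {\rm(G)},
\begin{equation}\label{G1}
|\psi-c|\leq\tfrac12\alpha_\delta+\vartheta\text{ in }\Om',\qquad d_i(\psi-c)+\tfrac12\alpha_\delta\leq\vartheta\text{ in }B_i .
\end{equation}
\end{prop}

\begin{proof}
Fix first $\gamma$ and $\rho=\e^\gamma$. We claim that $\|\psi-\varphi\|_{L^\infty(\R^2)}=o(1)$.

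Let $R:=-\alpha_\delta^{-1}\n^\bot h-fj$. By \eqref{EqA} and \eqref{EstU},
\[
|R|\leq C(\e/\delta+1-|v|^2)(|\n_Av|+L/\delta),
\]
so $\|R\|_{L^1}\prec\e$. Taking the curl gives $-\Div(\alpha_\delta^{-1}\n h)+h=J+\curl R$. After mollification we find, in $\Om'$,
\[
L\big[-\Div(\alpha_\delta^{-1}\n(\varphi-\psi))+\varphi-\psi\big]=f_1+\curl f_2+\Div f_3,
\]
where
\begin{gather*}
f_1=\omega_\rho*J-2\pi\sum_id_i\omega_\rho(\cdot-z_i),\qquad f_2=\omega_\rho*R,\\
f_3=\omega_\rho*(\alpha_\delta^{-1}\n h)-\alpha_\delta^{-1}\omega_\rho*\n h .
\end{gather*}
The function $J$ is supported in the discs $\overline B(z_i,2\e^{1/4})$ and has integral $2\pi d_i$ on each. Also $|J|\leq C(|\n v|^2+|A|^2+|h|)$, so $\|J\|_{L^1}\prec1$. Hence $\|f_1\|_{L^\infty}\prec\e^{1/4}\rho^{-3}$. Next $\|f_2\|_{L^\infty}\prec\e\rho^{-2}$. Finally $|f_3|\leq C(\rho/\delta)\,\omega_\rho*|\n h|$, so $\|f_3\|_{L^4}\prec\rho^{1/2}$. These three norms tend to $0$, because $\gamma\leq1/20$. Outside $\Om'$ we have $\varphi=o(1)$ by \eqref{Osc}. The claim now follows from the $L^\infty$ estimate \cite[Theorem 8.16]{GT}.

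Since $\delta\varphi=\omega_\rho*H_\e$, we get $\|\delta\psi-H_\e\|_{L^2}=o(1)$. We apply Lemma \ref{LemMove} and \eqref{Osc}. Two insertions give \eqref{M1}, a removal and an insertion give \eqref{M2}, two removals give \eqref{M3}, and single operations give \eqref{G1}. All of them hold with $\vartheta=C\sqrt\gamma$ for $\e<\e_\gamma$, where $\e_\gamma$ does not depend on the configuration. We conclude by letting $\gamma=\gamma(\e)$ tend to $0$ slowly enough.
\end{proof}

With $c=0$, \eqref{G1} shows that global minimizers have profile $0$.

\section{The bound on the current}\label{SecUpper}

In this section we are in case (M) and $H_\e\rightharpoonup H$. We take $\delta$ as the unit of length. Thus $\Psi(x):=\psi(\delta x)$, and $z_i$, $B_i$ now denote the rescaled points and discs. By \eqref{M1} along segments,
\begin{equation}\label{Lip}
|\Psi(x)-\Psi(x')|\leq C(1+|x-x'|)\quad\text{in }\R^2 .
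\end{equation}
Hence $\delta\psi\to H$ uniformly, and $H$ is Lipschitz and vanishes on $\p\Om$. Equation \eqref{London} becomes
\begin{equation}\label{Cell}
\Da\Psi=\beta-\sum_id_i\varpi_i,\qquad\beta:=\beta_\e+\delta^2\Psi=\beta_\e+O(\delta),
\end{equation}
where $\varpi_i\geq0$ is smooth and supported in $B_i$. Below we only consider points $x$ such that $\delta x$ stays in a compact subset of $\Om$.

\subsection{The field near a vortex}

The next lemma is an approximate form of the quadratic growth in the obstacle problem \cite{Ca}.

\begin{lem}\label{LemQuad}
Let $W_i:=d_i\Psi+\alpha/2$. There is $r_0>0$ such that, for $r\leq r_0$,
\[
\sup_{B(z_i,r)}|W_i-W_i(z_i)|\leq C(r^2+\vartheta).
\]
\end{lem}

\begin{proof}
Let $w_i:=W_i-W_i(z_i)+\vartheta$. We work in $B(z_i,r_1)$, where $r_1\leq\eta/10$ is small and fixed. By \eqref{M2}, $w_i\geq0$ there, and $w_i\leq2\vartheta$ on the discs of degree $d_i$. By \eqref{M3}, $w_i>b^2/2$ on the discs of degree $-d_i$. By \eqref{Cell}, $\Da w_i\leq C$ outside the discs of degree $-d_i$, and $\Da w_i\geq-C$ outside those of degree $d_i$.

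So $\hat w_i:=\min(w_i,b^2/2)$ satisfies $\Da\hat w_i\leq C$, and \eqref{WH} gives
\[
r^{-1}\|\hat w_i\|_{L^2(B(z_i,r))}\leq C(r^2+\vartheta)\qquad\text{for }r\leq r_1/2 .
\]
Suppose that $d_l=-d_i$ and $|z_l-z_i|\leq r_2$, with $r_2\leq r_1/4$. By \eqref{M3}, $w_i+w_l\geq b^2-Cr_2$ in $B(z_i,r_2)$, so $\hat w_i+\hat w_l\geq b^2/2$ there. For a small fixed $r_2$ this contradicts the last estimate, used at $z_i$ and at $z_l$ with $r=2r_2$.

Hence only discs of degree $d_i$ meet $B(z_i,r_2/2)$. In this disc $\Da w_i\leq C$ and $\Da(w_i-2\vartheta)^+\geq-C$. We conclude with \eqref{WH} and \eqref{LMP}.
\end{proof}

Let $\tilde\Psi:=\Psi\circ\chi^{-1}$, $P:=\n\tilde\Psi$ and $\mathfrak r(y):=\dist(\chi^{-1}(y),\{z_i\})$. Fix a small $r>0$ and a unit vector $e$, and take $\e$ so small that $\vartheta\leq r^2$.

Where $\mathfrak r\geq r$, the interior gradient estimate and \eqref{Lip} give $|P|\leq C_r$. Where $r\leq\mathfrak r\leq2r$, the same estimate and Lemma \ref{LemQuad} give $|\n W_i|\leq Cr$ for the nearest vortex $z_i$. Since $W_i=(d_i\tilde\Psi+V)\circ\chi$, this means $\dist(P,K)\leq C_1r$, with $C_1$ independent of $r$. Therefore
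\[
g:=\begin{cases}\big(e\cdot P-k(e)-C_1r\big)^+&\text{where }\mathfrak r\geq r,\\0&\text{where }\mathfrak r\leq2r\end{cases}
\]
is well defined, locally Lipschitz and bounded by $C_r$.

\begin{lem}\label{LemSlope}
Let $O\Subset\Om$ be open. If $g\leq r$ in $O/\delta$ for small $\e$, then $\p_eH\leq k(e)+Cr$ a.e. in $O$, with $C$ independent of $r$.
\end{lem}

\begin{proof}
For a segment $[y,y+re]\subset O/\delta$ we have
\[
\tilde\Psi(y+re)-\tilde\Psi(y)\leq r(k(e)+Cr).
\]
If $\mathfrak r\geq r$ on the segment, this follows from $g\leq r$. Otherwise the segment lies in $\chi(B(z_i,Cr))$ for some $i$. There $\tilde\Psi={\rm const}-d_iV+O(r^2)$ by Lemma \ref{LemQuad}, and $-d_i\n V\in K$. We add these inequalities along a line and use that $\delta\tilde\Psi(\cdot/\delta)\to H$ uniformly.
\end{proof}

\subsection{A H\"older estimate at all scales}

We adapt Morrey's argument for quasiregular gradients [\cite{Mo}, \cite[Chapter 12]{GT}] to a truncated derivative. Nothing is assumed on the set $\{g=0\}$, which contains the vortices.

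\begin{lem}\label{LemHolder}
Let $\Phi$ be smooth and $g$ be locally Lipschitz in a disc $B_R$, with $0\leq g\leq N$. Assume that $\n g=\n\p_e\Phi$ and $|\mathfrak a:D^2\Phi|\leq N/R$ on $\{g>0\}$. Then
\[
|g(y)-g(y')|\leq CN(|y-y'|/R)^\sigma\quad\text{in }B_{R/8},
\]
where $C$ and $\sigma>0$ depend only on the ellipticity constants of $\mathfrak a$.
\end{lem}

\begin{proof}
By scaling we may take $R=N=1$. For a symmetric $2\times2$ matrix $S$,
\[
|\mathfrak a^{1/2}S\mathfrak a^{1/2}|^2=(\mathfrak a:S)^2-2\det\mathfrak a\,\det S .
\]
Dividing by $\det\mathfrak a$ we get $|S|^2\leq-C\det S+C'(\mathfrak a:S)^2$. Put $q:=\p_{e^\bot}\Phi$ and $Q:={\bf1}_{\{g>0\}}|D^2\Phi|$. Then, almost everywhere,
\[
|\n g|\leq Q,\qquad Q^2\leq-C\,\n g\wedge\n q+C' .
\]
For a cutoff $\zeta$ we have $\int\zeta^2\n g\wedge\n q=-\int g\,\n\zeta^2\wedge\n q$, and $g|\n q|\leq Q$. Hence $\int_{B_{1/2}}Q^2\leq C$.

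Let $y\in B_{1/4}$, $t\leq1/4$ and $I(t):=\int_{B(y,t)}Q^2$. Let $g_t$ be the minimum of $g$ on $\p B(y,t)$. On this circle $g-g_t$ vanishes wherever $g$ does, and $g-g_t\leq\int_{\p B(y,t)}Q$. So, for a.e. $t$,
\[
\Big|\int_{B(y,t)}\n g\wedge\n q\Big|=\Big|\int_{\p B(y,t)}(g-g_t)\p_\tau q\Big|\leq\Big(\int_{\p B(y,t)}Q\Big)^2\leq2\pi tI'(t).
\]
Thus $I\leq C_2(tI'+t^2)$ with $C_2\geq1$, and $t^{-1/C_2}(I+t^2)$ is nondecreasing. It follows that $\int_{B(y,t)}|\n g|^2\leq Ct^{1/C_2}$. Morrey's Dirichlet growth theorem \cite[Theorem 7.19]{GT} ends the proof.
\end{proof}

By \eqref{NonDiv} and \eqref{Cell}, $\mathfrak a:D^2\tilde\Psi=\beta_\e+O(\delta)$ where $\mathfrak r\geq r$. So Lemma \ref{LemHolder} applies to $\tilde\Psi$ and $g$, with $N$ independent of $\e$, on discs of radius $R=O(1/(\beta_\e+\delta))$.

\subsection{Proof of Theorem \ref{ThmB}(1)}\label{SecB}

Each $B_i$ contains a zero of $u_\e$, and there are no other zeros. So $S$ is the limit of the sets $\{\delta z_i\}$. On compact subsets of $\Om\setminus S$ the right-hand side of \eqref{London} vanishes for small $\e$. There $\delta\psi$ is bounded in $H^1$ by Caccioppoli's inequality, and homogenization gives $\mu=0$.

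Let $x_0\in S\cap\Om$ and choose $z_i$ with $\delta z_i\to x_0$. Here $\beta_\e=O(\delta)$, so we may use Lemma \ref{LemHolder} in the disc of center $\chi(z_i)$ and radius $\dist(x_0,\p\Om)/(2\delta)$. Since $g(\chi(z_i))=0$, there is $s>0$, independent of $\e$, such that $g\leq r$ in $B(x_0,s)/\delta$. By Lemma \ref{LemSlope}, $\p_eH\leq k(e)+Cr$ in $B(x_0,s)$. Finally, any neighborhood of $K$ contains the intersection of finitely many half-planes $\{p\,|\,p\cdot e\leq k(e)+Cr\}$ with $r$ small. \qed

\subsection{Proof of Theorem \ref{ThmA}(1)}\label{SecA}

By Lemma \ref{LemSlope} it suffices to show, for fixed $r$ and $e$, that $g\to0$ uniformly in $O/\delta$ for every $O\Subset\Om$. Suppose instead that $g(y_\e)\geq\kappa>0$ along a subsequence, with $y_\e\in O/\delta$.

Let $R:=1/\beta_\e$. By assumption $1\ll R\ll1/\delta$. Let $n_\e\in\Z^2$ be a nearest lattice point to $y_\e$. By \eqref{Lip} and Lemma \ref{LemHolder} we may assume that, locally uniformly in $x\in\R^2$,
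\[
\frac{\Psi(n_\e+Rx)-\Psi(n_\e)}R\to\Phi(x),\qquad g(n_\e+Rx)\to g_\infty(x).
\]
Here $\Phi$ is Lipschitz, $g_\infty$ is bounded and continuous, and $g_\infty(0)\geq\kappa$. The first limit is the same with $\tilde\Psi$ in place of $\Psi$, since $\chi-{\rm id}$ is bounded. We may also assume that the sets $\{(z_i-n_\e)/R\}$ converge locally to a closed set $S_\infty$. Then $g_\infty=0$ on $S_\infty$.

Outside $S_\infty$, homogenization of \eqref{Cell} gives $\Div(\Ah\n\Phi)=1$. This equation has no Lipschitz solution in the whole plane, so $S_\infty\neq\emptyset$. Away from $S_\infty$ we may apply Lemma \ref{LemHolder} to each component of $P$ plus a large constant. Thus $P(n_\e+R\,\cdot)$ is locally equicontinuous there, and it converges locally uniformly to $\n\Phi$. Consequently
\[
g_\infty=\big(\p_e\Phi-k(e)-C_1r\big)^+\quad\text{in }\R^2\setminus S_\infty .
\]
Hence $\Div(\Ah\n g_\infty)=0$ wherever $g_\infty>0$. After a linear change of variables, $g_\infty$ is a bounded subharmonic function in $\R^2$, so it is constant. It vanishes on $S_\infty$, which contradicts $g_\infty(0)\geq\kappa$. \qed

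\subsection{Proof of Theorem \ref{ThmC}(1)}\label{SecC}

Let $W:=\Psi+\alpha/2$. Since $\Da\alpha=\Delta\ln\alpha$, \eqref{Cell} and the assumption give $\Da W\geq\kappa>0$ outside the discs of degree $+1$.

Let $n_\e\in\Z^2$, with $\delta n_\e$ in a compact subset of $\Om$. Lemma \ref{LemQuad} near the vortices, and the gradient estimate away from them, show that the functions $W(n_\e+\cdot)-W(n_\e)$ are asymptotically equicontinuous. After extraction they converge locally uniformly to a continuous function $w$ which satisfies \eqref{Lip}, and the translated vortices of degree $+1$ converge to a closed set $S_+$.

We have $\Da w\geq\kappa$ outside $S_+$. By \eqref{M2}, each $z\in S_+$ minimizes $w$ in $B(z,\eta/4)$. So near $z$ the function $w-w(z)$ is nonnegative, vanishes on $S_+$, and is a subsolution where it is positive. Thus $\Da w$ is a nonnegative measure in $\R^2$.

Caccioppoli's inequality and \eqref{Lip} bound $\int|\n w|^2$ on unit discs, and $\n w=0$ a.e. on $S_+$. We test $\Da w$ with a cutoff which equals $1$ on $B_R$ and $0$ outside $B_{2R}$, for $R\geq1$. This gives $\kappa|B_R\setminus S_+|\leq CR$. By the Cauchy-Schwarz inequality, $\int_{B_R}|\n w|\leq CR^{3/2}$ for every disc of radius $R$.

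The points $n_\e$ were arbitrary. So for fixed $R$ we have $|\n(\omega_R*W)|\leq CR^{-1/2}+o(1)$ in $O/\delta$, for every $O\Subset\Om$. Since $\delta(\omega_R*W)(\cdot/\delta)\to H$, we get $|\n H|\leq CR^{-1/2}$ for all $R$. Hence $H=0$. \qed

\section{Construction of the metastable states: proof of Theorem \ref{ThmD}}\label{SecConstr}

\noindent{\bf Step 1. The reference field.}
If $h_0=\infty$ let $H^\e:=H$. Otherwise let $H^\e\in H^1_0(\Om)$ solve $-\Div(\Ah\n H^\e)+H^\e+\delta\h/L=\mu$. In both cases $H^\e\to H$ smoothly, and
\[
\mu_\e:=-\Div(\Ah\n H^\e)+H^\e+\delta\h/L
\]
satisfies $\supp\mu_\e^\pm\subset\Sigma^\pm$ and $\delta|\mu_\e|\leq\beta_\e+C\delta$. Let $\psi^0\in H^1_0(\Om)$, extended by $0$, solve
\begin{equation}\label{Ref}
-\Div(\alpha_\delta^{-1}\n\psi^0)+\psi^0+\h/L=\mu_\e/\delta\quad\text{in }\Om .
\end{equation}
The second order two-scale expansion built on $H^\e$ satisfies the equation and the boundary condition of $\delta\psi^0$ up to uniform errors $O(\delta)$. The maximum principle gives the classical estimate $|\delta\psi^0-H^\e|\leq C\delta$ \cite[Chapter 1]{BLP}.

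From now on $\delta$ is the unit of length, also for the chemical potentials. The function $\Psi^0:=\psi^0(\delta\,\cdot)$ has bounded oscillation on unit discs, and $\Da\Psi^0=O(\delta)$ in $\Om/\delta$. Gradient estimates, in the interior and up to the boundary, give $|\n\Psi^0|\leq C$.

\medskip\noindent{\bf Step 2. Selection of the traps.}
The set $\n H(\Sigma^+)\cup(-\n H(\Sigma^-))$ is a compact subset of $\T$. So there are $D>0$ and $\kappa\in(0,b^2/8]$ such that each of its points has a trap contained in $B(0,D)$, with a gap at least $5\kappa$ between the two minima.

Fix an integer $N\geq2D+3$ and give to $n\in N\Z^2$ the sign $\sigma_n:=(-1)^{n_1/N}$. Call $n$ a \emph{site} if $B(n,R_0)\subset\Om/\delta$ and $\dist(\delta n,\Sigma^{\sigma_n})\leq\sqrt\delta$. The constant $R_0\geq D+2$ is chosen as follows.

For a site $n$, let $p$ be the value of $\sigma_n\n H$ at a point of $\Sigma^{\sigma_n}$ nearest to $\delta n$. By Step 1, the function $\sigma_n\Psi^0(n+\cdot)-p\cdot\chi$ has oscillation at most $C+o(1)$ in $B(0,R_0)$, with $C$ independent of $R_0$. Its image under $\Da$ is $O(\delta)$. By De Giorgi's estimate \cite[Theorem 8.22]{GT} we can fix $R_0$ so that its oscillation in $B(0,D)$ is at most $\kappa$.

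So for every site there is an open set $T_n\subset B(n,D)$ such that $W^0_n:=\sigma_n\Psi^0+\alpha/2$ satisfies
\[
W^0_n\geq t_n+4\kappa\text{ on }\p T_n,\qquad t_n:=\min_{\overline{T_n}}W^0_n .
\]
Every point of $\Sigma^\pm/\delta$ is within a bounded distance of a site of sign $\pm$.

\medskip\noindent{\bf Step 3. The chemical potentials.}
Let $\Gamma_n:=\min(W^0_n-t_n,4\kappa)$ in $T_n$ and $\Gamma_n:=4\kappa$ elsewhere. Let $0\leq\zeta_n\leq1$ be $1$-Lipschitz, equal to $1$ on $B(n,D)$ and to $0$ outside $B(n,D+1)$. We define
\[
c:=\Psi^0+\sum_{\text{sites }n}\sigma_n\zeta_n\big(\tfrac12\alpha-\Gamma_n\big),\qquad\Gamma:=\tfrac12\alpha-|c-\Psi^0| .
\]
These functions have a Lipschitz constant $\Lambda_0\geq1$ independent of $\e$, and $c=0$ outside $\Om/\delta$. We have $\Gamma=\Gamma_n\geq0$ in $T_n$, and $\Gamma\geq4\kappa$ outside the traps. Moreover
\begin{equation}\label{Const}
c=\sigma_nt_n\quad\text{in }T_n\cap\{\Gamma<4\kappa\},
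\end{equation}
so $c$ is locally constant in $\{\Gamma<4\kappa\}$. Each $T_n$ contains a disc of radius $\kappa/(4\Lambda_0)$ on which $\Gamma\leq\kappa/4$.

Let $\mathcal C$ be the set of the $5\Lambda_0$-Lipschitz functions $c'$ which vanish outside $\Om/\delta$ and satisfy
\[
|c'-c|\leq\kappa/2,\qquad c'=c\text{ on }\{\Gamma\leq2\kappa\}.
\]
For $c'\in\mathcal C$, the function $\Gamma':=\alpha/2-|c'-\Psi^0|$ equals $\Gamma$ on $\{\Gamma\leq2\kappa\}$ and exceeds $3\kappa/2$ elsewhere.

\medskip\noindent{\bf Step 4. The vortices lie in the traps.}
Let $c'\in\mathcal C$, and apply Proposition \ref{PropRed} to any minimizer of $\G_{c'}$. We claim that, if $\beta_H$ is small enough, then
\begin{equation}\label{Trapped}
|\Psi-\Psi^0|\leq\kappa\quad\text{and}\quad\bigcup_iB_i\subset\{\Gamma<2\kappa\}.
\end{equation}
The second inequality in \eqref{G1} gives
\begin{equation}\label{OnDiscs}
d_i(\Psi-\Psi^0)\leq\vartheta-\Gamma'\leq\vartheta\quad\text{in }B_i .
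\end{equation}
Let $w:=(\Psi^0-\Psi-\kappa/2)^+$. It has compact support in $\Om'/\delta$, because $\Psi=0$ and $\Psi^0=o(1)$ outside this set. By \eqref{OnDiscs} it vanishes near the discs of degree $-1$. Subtracting \eqref{London} from \eqref{Ref} we obtain
\[
\Da w\geq-\delta\mu_\e^+(\delta\,\cdot)\quad\text{in }\R^2 .
\]
At a point of a positive trap where $\Gamma\leq\kappa/4$, the first inequality in \eqref{G1} reads $\Psi\geq\Psi^0-\Gamma-\vartheta$. So $w=0$ at such points.

Suppose that $M:=\max w>0$. By the strong maximum principle, $M$ is attained at a point of $\Sigma^+/\delta$. Within a bounded distance of this point, $M-w$ equals $M$ on a disc of radius $\kappa/(4\Lambda_0)$. Applying \eqref{WH} to $M-w$ gives $M\leq C_H(\beta_\e+\delta)$, where $C_H$ depends only on $\Om$, $\alpha$, $H$ and $h_0$.

Choose $\beta_H:=\kappa/(2C_H)$. Then $M\leq\kappa/2$, that is, $\Psi^0-\Psi\leq\kappa$. The same argument with the signs exchanged gives $\Psi-\Psi^0\leq\kappa$. Now \eqref{OnDiscs} yields $\Gamma'\leq\kappa+\vartheta<3\kappa/2$ in each $B_i$, and \eqref{Trapped} follows.

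By \eqref{Trapped}, the vorticity $J$ of such a minimizer is supported where all the elements of $\mathcal C$ coincide. So all the energies $\G_{c''}$, $c''\in\mathcal C$, take the same value on it. Hence these energies have the same minimum and the same minimizers.

Let $(v,A)$ be one of these minimizers. By \eqref{Trapped}, Step 1 and Proposition \ref{PropRed}, $H_\e\to H$ in $L^2$, and therefore weakly in $H^1$.

\medskip\noindent{\bf Step 5. The configuration $(Uv,A)$ is $\eta$-metastable, with $\eta:=\kappa/(8\Lambda_0)$.}
Let $B$ be a disc of radius $\eta$. It suffices to find $c'\in\mathcal C$ which is constant on $B$. Indeed a perturbation supported in $B$ then changes $\F$ and $\G_{c'}$ by the same amount.

If $\Gamma<4\kappa$ on $B$, take $c'=c$. Otherwise $\Gamma\geq3\kappa$ on the concentric disc $2B$. Let $\bar c$ be a value of $c$ on $2B$, with $\bar c=0$ if $2B\not\subset\Om/\delta$. Let $0\leq\zeta\leq1$ be $\eta^{-1}$-Lipschitz, equal to $1$ on $B$ and to $0$ outside $2B$. Since $|c-\bar c|\leq4\eta\Lambda_0=\kappa/2$ on $2B$, the function $c':=c+\zeta(\bar c-c)$ belongs to $\mathcal C$.

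\medskip\noindent{\bf Step 6. It is a local minimizer in $\HH$.}
Here $\e$ is fixed. Let $(v',A')\in\HH$ with $\|v'-v\|_{H^1}$ small. By density we may assume that $v'-v$ is smooth up to the boundary. Let $Y:=\{|v'-v|\geq1/4\}$. By the boxing inequality and the coarea formula \cite[Chapter 5]{Zi}, the one-dimensional Hausdorff content of $Y$ is $O(\|v'-v\|_{W^{1,1}})$. So $c(Y)$ is contained in an open set $I\subset\R$ whose measure tends to $0$ with $\|v'-v\|_{H^1}$.

Let $\mathcal V$ be the finite set formed by $0$ and the numbers $\sigma_nt_n$. Suppose that $|I|$ is smaller than $\kappa/2$ and than half of the smallest gap in $\mathcal V$. Then there is a $2$-Lipschitz map $\theta:\R\to\R$ which fixes the points of $\mathcal V$, is locally constant on $I$, and satisfies $|\theta(t)-t|\leq\kappa/2$. [On each component of $\R\setminus\mathcal V$, take $\theta'$ constant outside $I$.]

By \eqref{Const}, $c':=\theta\circ c$ belongs to $\mathcal C$, and $\n c'=0$ on $Y\cup\{\Gamma<4\kappa\}$. In the rest of the domain $|v|>3/4$ and $|v'-v|<1/4$. There
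\[
\Theta(v',A')-\Theta(v,A)=\n\,\Xi(v,v'),
\]
where $\Xi$ is a smooth compactly supported function on $\C^2$ such that $\Xi(z,z')=\arg(z'/z)$ for $3/4\leq|z|\leq1$ and $|z'-z|\leq1/4$. Since $\Xi(v,v')\in H^1$ and $\n^\bot c'$ is orthogonal to gradients, the two configurations have the same tilt. Hence
\[
\F(v',A')-\F(v,A)=\G_{c'}(v',A')-\G_{c'}(v,A)\geq0 .
\]
This ends the proof of Theorem \ref{ThmD}. \qed

\appendix
\section{Diluted round inclusions}

We check \eqref{W} for a smooth version of the pinning term of \cite{DS}. Let $\alpha_0:[0,\infty)\to[b^2,1]$ be smooth and nondecreasing, equal to $b^2$ near $0$ and to $1$ near infinity. For a small dilution parameter $\lambda$, independent of $\e$, let $\alpha$ be the periodic function equal to $\alpha_0(|x|/\lambda)$ in $[-1/2,1/2]^2$. Let $\xi$ solve
\[
r\,(r\alpha_0^{-1}\xi')'=\alpha_0^{-1}\xi,\qquad\xi(0)=0,\qquad\xi'(\infty)=1 .
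\]
Then $\xi$ is linear near $0$, $\xi'>0$, and $\xi=r+{\rm const}/r$ for large $r$.

\begin{prop}\label{PropRound}
Assume that $\alpha_0'/(2\xi')$ attains its maximum $j_0$ at a single point $r_*$, with nonzero second derivative. Then \eqref{W} holds for small $\lambda$, and $\lambda K\to\overline B(0,j_0)$ as $\lambda\to0$.
\end{prop}

The critical current is thus asymptotically isotropic, and equal to
\[
j_c=\frac{|\ln\e|}{\lambda\delta}\,\max_r\frac{\alpha_0'(r)}{2\xi'(r)} .
\]

\begin{proof}
The components $\theta_i$ of $\chi(\lambda x)/\lambda-x$ are $\lambda^{-1}$-periodic and vanish at $0$. In a period cell they solve $-\Div(\alpha_0^{-1}\n\theta_i)=\p_i(\alpha_0^{-1}-1)$. Since $\alpha_0^{-1}-1$ has compact support, their Dirichlet integrals over the cell are bounded. By elliptic regularity they converge, smoothly on compact sets, to the unique entire solutions with finite Dirichlet integral which vanish at $0$. Thus $\chi(\lambda x)/\lambda\to\xi(|x|)x/|x|$.

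It follows that $V(\lambda y)\to F(|y|)$ smoothly on compact sets, where $F\circ\xi=\alpha_0/2$ and $F'\circ\xi=\alpha_0'/(2\xi')$. Since $\n V$ vanishes outside the images of the inclusions, $\lambda K\to\overline B(0,j_0)$. Since $\alpha$ is even, $V$ is even and $k(e)=\max\p_eV$.

For a unit vector $e$, the function $\p_e[F(|y|)]$ has a unique maximum point $\xi(r_*)e$, which is nondegenerate. By the implicit function theorem, $\p_eV$ attains its maximum at a point $y(e)$ such that $e\mapsto y(e)/\lambda$ is $C^1$-close to $e\mapsto\xi(r_*)e$. These points bound a $C^1$ Jordan domain $T$, and $e$ points strictly out of $T$ at $y(e)$.

Let $p\in{\rm int}\,K$. At $y(e)$ we have $\p_e(p\cdot y+V)=p\cdot e+k(e)>0$. So the minimum of $p\cdot y+V$ over $\overline T$ is not attained on $\p T$, and $\chi^{-1}(T)$ is a trap for $p$.
\end{proof}

The assumption of Proposition \ref{PropRound} can be met for every $b\in(0,1)$. Indeed one may prescribe $F$ first. With $\alpha_0=2F(\xi)$, the equation for $\xi$ reduces to $r\xi'=F(\xi)\big(2\int_0^\xi sF(s)^{-2}ds\big)^{1/2}$, which is solved by quadrature.

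\begin{thebibliography}{99}
\bibitem{ASS} A. Aftalion, E. Sandier and S. Serfaty. Pinning phenomena in the Ginzburg-Landau model of superconductivity. \emph{J. Math. Pures Appl.}, 80:339--372, 2001.
\bibitem{AN1} G. Alessandrini and V. Nesi. Univalent $\sigma$-harmonic mappings. \emph{Arch. Ration. Mech. Anal.}, 158:155--171, 2001.
\bibitem{AN2} G. Alessandrini and V. Nesi. Locally invertible $\sigma$-harmonic mappings. arXiv:1810.03003.
\bibitem{Bean} C. P. Bean. Magnetization of hard superconductors. \emph{Phys. Rev. Lett.}, 8:250--253, 1962.
\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou. \emph{Asymptotic analysis for periodic structures}. North-Holland, 1978.
\bibitem{BR} L. Berlyand and V. Rybalko. Pinning by holes of multiple vortices in homogenization for Ginzburg-Landau problems. arXiv:1105.4369.
\bibitem{BBH} F. Bethuel, H. Brezis and F. H\'elein. \emph{Ginzburg-Landau vortices}. Birkh\"auser, 1994.
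\bibitem{Ca} L. A. Caffarelli. The obstacle problem revisited. \emph{J. Fourier Anal. Appl.}, 4:383--402, 1998.
\bibitem{Ch} S. J. Chapman. A hierarchy of models for type-II superconductors. \emph{SIAM Rev.}, 42:555--598, 2000.
\bibitem{CR} S. J. Chapman and G. Richardson. Vortex pinning by inhomogeneities in type-II superconductors. \emph{Phys. D}, 108:397--407, 1997.
\bibitem{CJ} A. Contreras and R. L. Jerrard. Local minimizers with unbounded vorticity for the 2d Ginzburg-Landau functional. arXiv:1911.06914.
\bibitem{CS} A. Contreras and S. Serfaty. Large vorticity stable solutions to the Ginzburg-Landau equations. arXiv:1109.1837.
\bibitem{DVR} M. D\'iaz-Vera and C. Rom\'an. First critical field in the pinned three dimensional Ginzburg-Landau model of superconductivity. arXiv:2507.10915.
\bibitem{DS} M. Dos Santos. Magnetic Ginzburg-Landau energy with a periodic rapidly oscillating and diluted pinning term. arXiv:1904.02381.
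\bibitem{DRS} M. Dos Santos, R. Rodiac and E. Sandier. The Ginzburg-Landau energy with a pinning term oscillating faster than the coherence length. \emph{Interfaces Free Bound.}, 25:491--515, 2023.
\bibitem{DuS} M. Duerinckx and S. Serfaty. Mean-field dynamics for Ginzburg-Landau vortices with pinning and forcing. \emph{Ann. PDE}, 4, 2018. arXiv:1702.01919.
\bibitem{Fe} W. M. Feldman. Limit shapes of local minimizers for the Alt-Caffarelli energy functional in inhomogeneous media. \emph{Arch. Ration. Mech. Anal.}, 240, 2021.
\bibitem{GT} D. Gilbarg and N. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.
\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin. Stable defects of minimizers of constrained variational principles. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 5:297--322, 1988.
\bibitem{LM} L. Lassoued and P. Mironescu. Ginzburg-Landau type energy with discontinuous constraint. \emph{J. Anal. Math.}, 77:1--26, 1999.
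\bibitem{Mo} C. B. Morrey. On the solutions of quasi-linear elliptic partial differential equations. \emph{Trans. Amer. Math. Soc.}, 43:126--166, 1938.
\bibitem{Pr} L. Prigozhin. On the Bean critical-state model in superconductivity. \emph{European J. Appl. Math.}, 7:237--247, 1996.
\bibitem{Ri} T. Rivi\`ere. Dense subsets of $H^{1/2}(S^2,S^1)$. \emph{Ann. Global Anal. Geom.}, 18:517--528, 2000.
\bibitem{Ro} R. Rodiac. Stability conditions for mean-field limiting vorticities of the Ginzburg-Landau equations in 2D. arXiv:2310.01172.
\bibitem{Rom} C. Rom\'an. Metastability of the Meissner state in the three-dimensional Ginzburg-Landau model with pinning. arXiv:2611.00398.
\bibitem{SS} E. Sandier and S. Serfaty. \emph{Vortices in the magnetic Ginzburg-Landau model}. Birkh\"auser, 2007.
\bibitem{Zi} W. P. Ziemer. \emph{Weakly differentiable functions}. Springer, 1989.
\end{thebibliography}
\end{document}
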